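\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\upshape(\arabic{enumi})}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Ascr}{\mathscr{A}}
\newcommand{\Escr}{\mathscr{E}}
\newcommand{\Oscr}{\mathscr{O}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\hfr}{\mathfrak{h}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
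\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\spec}{\mathrm{sp}}

\begin{document}

\title{Ekedahl-Oort strata and the Tate conjecture\\ for modular surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Tate conjecture for the reductions of every Hilbert modular surface modulo a set of primes of density one. We prove the same for elliptic modular surfaces, which gives the conjecture of Birch and Swinnerton-Dyer for the universal elliptic curve at these primes. For Siegel modular threefolds we obtain the Tate conjecture modulo all but finitely many primes.

The new cycles belong to modular forms with complex multiplication at their supersingular primes. To find them we map the given variety to a unitary Shimura variety of large dimension. There we compare divisors with divisors on the union of the three-dimensional Ekedahl-Oort strata.
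\end{abstract}


\section*{Introduction}

\subsection*{Starting point: Hilbert modular surfaces}
Let $X$ be a smooth projective surface over a finite field. The Tate conjecture says that the Frobenius invariants in $H^2(X_{\overline{\FF}_p},\QQ_\ell(1))$ are spanned by classes of curves. It is equivalent to the finiteness of the Brauer group of $X$ (\cite{Mi}). It is known for surfaces dominated by products of curves and for K3 surfaces, but for few other surfaces of general type.

Let $F$ be a real quadratic field and let $S$ be a Hilbert modular surface for $F$. The essential part of $H^2(S)$ is a sum of four-dimensional Galois representations $V_\pi$, indexed by Hilbert eigenforms $\pi$ of weight $(2,2)$. Three sources of curves on the reduction of $S$ modulo $p$ have been found.
\begin{enumerate}
\item
Curves in characteristic zero. They account for all Tate classes over number fields, by work of Harder, Langlands and Rapoport (\cite{HLR}), Klingenberg (\cite{Kl}), and Murty and Ramakrishnan (\cite{MR}).
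\item
If $p$ splits in $F$, the translates of these curves by partial Frobenius maps (Langer \cite{La1}).
\item
If $p$ is inert in $F$, the components of the supersingular locus. They give all Tate classes in $V_\pi$ if the Satake parameter of $\pi$ at $p$ is generic (Langer \cite{La2}, Tian and Xiao \cite{TX}). Xiao and Zhu (\cite{XZ}) have extended this to many other Shimura varieties.
\end{enumerate}
These results leave a gap which occurs for a positive proportion of all primes. If $\pi$ has complex multiplication, then for a set of primes of positive density the whole of $V_\pi$ consists of Tate classes over a finite extension of $\FF_p$. This also happens for primes that split in $F$, where the supersingular locus is a finite set. As the level of $S$ becomes more divisible, the density of the primes at which some such $\pi$ exists tends to $1$.

\subsection*{Main results}
We show that these classes are algebraic. Together with the three sources above this gives our first result (Theorem~\ref{HilbertMain}). We say that a variety $X$ over a number field \emph{satisfies the Tate conjecture at $p$} if it has good reduction at all places over $p$ and if these reductions satisfy the Tate conjecture over every finite extension of the residue field.

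\begin{introtheorem}\label{IntroHilbert}
Let $X$ be a smooth projective surface over a number field such that $X_\CC$ is birational to $\Gamma\backslash\hfr^2$ for a congruence subgroup $\Gamma$ of $\SL_2(F)$. Then $X$ satisfies the Tate conjecture at a set of primes of density one.
\end{introtheorem}

There is no condition on $F$ or on $\Gamma$. The same construction applies to two other classical families (Section~\ref{SecOther}).

\begin{introtheorem}\label{IntroElliptic}
Let $N\geq 5$. For all $p$ in a set of primes of density one, the elliptic modular surface over $X_1(N)$ satisfies the Tate conjecture at $p$. For these $p$ and every power $q$ of $p$, the universal elliptic curve over $\FF_q(X_1(N))$ satisfies the conjecture of Birch and Swinnerton-Dyer. Its rank over $\overline{\FF}_p(X_1(N))$ is twice the dimension of the space of forms in $S_3(\Gamma_1(N))$ with complex multiplication by fields in which $p$ is inert.
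\end{introtheorem}

\begin{introtheorem}\label{IntroSiegel}
Let $X$ be a smooth projective threefold over a number field such that $X_\CC$ is birational to $\Gamma\backslash\hfr_2$ for a congruence subgroup $\Gamma$ of $\Sp_4(\QQ)$. Then $X$ satisfies the Tate conjecture, in every codimension, at all but finitely many primes.
\end{introtheorem}

We do not obtain all primes in Theorems~\ref{IntroHilbert} and~\ref{IntroElliptic}. Apart from finitely many, the primes left out are those at which the Satake parameters of some eigenform satisfy an accidental multiplicative relation (Definition~\ref{DefRegular}). There may be infinitely many of them. Moreover our proof shows that the new curves exist but gives no equations for them.

\bigskip

The proofs have three steps. The first is a Lefschetz theorem in which the subvariety may be reducible and singular. For a smooth variety $U$ over $\overline{\FF}_p$ let $t(U)$ be the part of weight zero of $H^2(U,\QQ_\ell(1))$, modulo the classes of divisors. We show (Theorem~\ref{Lefschetz}):

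\begin{introtheorem}\label{IntroLefschetz}
Let $X$ be an irreducible projective variety over $\overline{\FF}_p$. Let $Z\subset X$ be a three-dimensional set-theoretic complete intersection which is contained in a smooth open subset $U$ of $X$, and let $Z_i$ be the smooth loci of its irreducible components. Then $t(U)\to\bigoplus_i t(Z_i)$ is injective.
\end{introtheorem}

In the second step we apply this to the Ekedahl-Oort stratification. Viehmann and Wedhorn (\cite{VW}) determined the dimensions and the closures of the strata for Shimura varieties of PEL type. The Hasse invariants of Boxer (\cite{Bo}) and of Goldring and Koskivirta (\cite{GK}) then show that the strata of dimension at most three form a set-theoretic complete intersection. For unitary groups of large rank at inert primes we check that these strata are dominated by Deligne-Lusztig varieties with $t=0$. This gives (Theorem~\ref{Unitary}):

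\begin{introtheorem}\label{IntroUnitary}
Let $\Ascr_0$ be the reduction, at an odd prime $p$ of good reduction, of a unitary Shimura variety of PEL type for a hermitian space of dimension at least $7$ over a CM field $E$. If $p$ is inert for $E$, then $t(\Ascr_0)=0$.
\end{introtheorem}

The third step takes place over $\CC$. The holomorphic $2$-forms with complex multiplication on our modular varieties are binary theta series. We show that they are restrictions of holomorphic $2$-forms on unitary Shimura varieties as in Theorem~\ref{IntroUnitary} (Proposition~\ref{Extension}). The curves we are looking for are then restrictions of divisors on the reductions of these larger varieties.

\bigskip

For the elliptic modular surface of level $4$, which is a K3 surface, the rank formula of Theorem~\ref{IntroElliptic} is due to Shioda (\cite{Shi1}, \cite{Shi2}). The analogue of Theorem~\ref{IntroSiegel} over number fields is due to Weissauer (\cite{We}), and we use his description of the holomorphic $2$-forms.

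The proof of Theorem~\ref{IntroLefschetz} combines Grothendieck's Lefschetz theory for the Picard group with a gluing argument over $\overline{\FF}_p$ of the kind used by Keel (\cite{Ke}). N\'eron-Severi groups of singular schemes over finite fields are studied in general by Shuddhodan and Srinivas (\cite{SS}). The description of supersingular strata by Deligne-Lusztig varieties follows Vollaard and Wedhorn (\cite{VoW}) and G\"ortz and He (\cite{GH}). The construction of holomorphic forms on unitary Shimura varieties from theta functions goes back to Kazhdan (\cite{Ka}), Shimura (\cite{Sh2}) and Anderson (\cite{An}), and their behavior under restriction is an instance of Kudla's seesaw principle. Our treatment of the forms without complex multiplication in Section~\ref{SecHilbert} is a variant of the arguments of Langer and of Tian and Xiao.

\tableofcontents

\bigskip

\noindent{\itshape Notation}. We fix a prime $\ell$ and an embedding $\Qbar\subset\CC$. The letter $p$ denotes a prime different from $\ell$, and $k=\overline{\FF}_p$. Varieties need not be connected. We write $H^2(X)$ for $H^2(X,\QQ_\ell(1))$ and $e(z)$ for $\exp(2\pi iz)$. The upper half plane is $\hfr$, and $\hfr_2$ is the Siegel space of degree two. Let $E$ be a CM field with maximal totally real subfield $E^+$. We call $p$ \emph{inert for $E$} if $p$ is unramified in $E$ and every prime of $E^+$ over $p$ remains prime in $E$.


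\section{Transcendental classes}

\subsection{Positive characteristic}
Let $U$ be a smooth variety over $k$. A model over a finite field defines a Frobenius automorphism of $H^2(U)$, whose weights are $\geq 0$ by \cite{De2}. Let $t(U)$ be the part of weight $0$ modulo the span of the classes of divisors. This is a contravariant functor for all morphisms of smooth varieties. Whether Frobenius has a root of unity as an eigenvalue on $t(U)$ does not depend on the model.

\begin{lemma}\label{Basic}
\begin{enumerate}
\item
Dense open immersions and universal homeomorphisms induce isomorphisms on $t$. A class in $H^2(U)$ is a combination of classes of divisors if and only if it vanishes on a dense open subset.
\item
If $U'\to U$ is dominant and generically finite, then $t(U)\to t(U')$ is injective.
\item
Let $X$ be smooth and projective over $\FF_q$ of dimension at most $3$. If no eigenvalue of Frobenius on $t(X_k)$ is a root of unity, then $X$ satisfies the Tate conjecture over every finite extension of $\FF_q$.
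\item
Let $X$ and $Y$ be smooth and projective over $k$ with supersingular Picard varieties. If $t(X)=t(Y)=0$, then $t(X\times Y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D\subset U$ be closed and nowhere dense. By purity, $H^2_D(U,\QQ_\ell(1))$ is spanned by the components of codimension one of $D$. The group $H^3_D(U,\QQ_\ell(1))$ injects into the first cohomology of a smooth open subset of these components, so its weights are $\geq 1$. This proves (1) for open immersions. A universal homeomorphism changes neither the cohomology nor $\Pic[1/p]$.

For (2) we may by (1) assume that $U'\to U$ is finite \'etale, and then we use the trace. In (3) the hypothesis implies that the invariants of every power of Frobenius in $H^2(X_k)$ lie in $\NS(X_k)\otimes\QQ_\ell$. Averaging over the Galois group gives the conjecture for divisors, and the hard Lefschetz theorem gives it for curves on a threefold. Finally (4) follows from the K\"unneth formula and Tate's theorem on homomorphisms of abelian varieties (\cite{Ta}).
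\end{proof}

If $U$ is a surface, $t(U)$ is the orthogonal complement of the N\'eron-Severi group in the cohomology of a smooth compactification. It therefore carries a perfect Frobenius invariant pairing. Pullback by a finite morphism multiplies this pairing by the degree.

\subsection{Characteristic zero and specialization}\label{SecSpec}
Let $U$ be a smooth variety over $\Qbar$ with a smooth compactification $\bar U$. Let $t(U)$ be the quotient of $H^2(\bar U(\CC),\QQ(1))$ by the classes of divisors. This is a polarizable Hodge structure which is functorial in $U$, and the analogues of Lemma~\ref{Basic}~(1) and~(2) hold. We set $t^{2,0}(U)=H^0(\bar U_\CC,\Omega^2)\subset t(U)_\CC$. By semisimplicity and the Lefschetz theorem on $(1,1)$-classes,
\begin{equation}\label{Generated}
\text{every Hodge substructure of $t(U)$ is generated by its $(2,0)$-part.}
\end{equation}

Choose $\bar U$ such that the boundary has normal crossings, and spread it out. For all places $v$ of $\Qbar$ over all but finitely many primes we obtain a reduction $U_v$ over $k$ and a surjection
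\[
\spec_v\colon t(U)\otimes\QQ_\ell\longrightarrow t(U_v).
\]
It is compatible with Frobenius and, after omitting finitely many further primes, with any given morphism.

\begin{definition}
Let $E$ be a CM field. We denote by $t_E(U)$ the largest Hodge substructure of $t(U)$ which is killed by $\spec_v$ for all $v$ over all but finitely many of the primes that are inert for $E$.
\end{definition}

For a morphism $f\colon U'\to U$ we have $f^*t_E(U)\subset t_E(U')$. If $f$ is dominant and generically finite, then $t_E(U)$ is the inverse image of $t_E(U')$ by Lemma~\ref{Basic}~(2).


\section{A Lefschetz theorem for reducible complete intersections}

Let $X$ be an irreducible projective variety over $k$ of dimension $d\geq 4$ with an ample line bundle. Let $f_1,\dots,f_{d-3}$ be sections of positive powers of this bundle. We assume that their common zero set $Z$ has dimension $3$ and is contained in a smooth open subset $U$ of $X$. Let $Z_i$ be the smooth loci of the reduced irreducible components of $Z$.

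\begin{theorem}\label{Lefschetz}
The map $t(U)\to\bigoplus_i t(Z_i)$ is injective.
\end{theorem}

Replacing the $f_i$ by powers, we may assume that they are sections of one very ample bundle $\Oscr(1)$. We add four sections without common zero on $Z$. This gives a finite morphism $\pi\colon X\to\PP^d$ such that $Z=\pi^{-1}(P)$ for a linear subspace $P$ of dimension $3$, and we give $Z$ this scheme structure. The subspace $P$ has an open neighborhood whose inverse image lies in $U$. Over this neighborhood $\pi$ is flat. In particular $Z$ is Cohen-Macaulay of pure dimension $3$.

\begin{lemma}\label{WeakLef}
The map $H^2(U)\to H^2(Z)$ is injective.
\end{lemma}

\begin{proof}
As $\pi|_U$ is quasi-finite, the complex $\mathcal K=R(\pi|_U)_*\QQ_\ell[d]$ lies in ${}^pD^{\geq 0}(\PP^d)$. The projection $q\colon\PP^d\setminus P\to\PP^{d-4}$ is affine, so $Rq_!\mathcal K$ lies in ${}^pD^{\geq 0}(\PP^{d-4})$ (\cite{BBD}~4.1.2). Hence $H^i_c(\PP^d\setminus P,\mathcal K)=0$ for $i\leq 3-d$, and $H^i(\PP^d,\mathcal K)\to H^i(P,\mathcal K)$ is injective for these $i$. As $\pi|_U$ is proper over a neighborhood of $P$, this is the map $H^{i+d}(U,\QQ_\ell)\to H^{i+d}(Z,\QQ_\ell)$.
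\end{proof}

\begin{lemma}\label{PicLef}
Every line bundle on $Z_{\rm red}$ has a positive power which extends to $U$.
\end{lemma}

\begin{proof}
Let $\mathscr I$ be the ideal of $Z$ and let $Z^{(n)}$ be defined by $\mathscr I^n$. The sheaf $\mathscr I^n/\mathscr I^{n+1}$ is a sum of copies of $\Oscr_Z(-n)$. As $Z$ is Cohen-Macaulay of dimension $3$, there is an $n_0$ with $H^2(Z,\Oscr_Z(-n))=0$ for $n\geq n_0$. Thus every line bundle on $Z^{(n_0)}$ extends to the formal completion of $X$ along $Z$. A power of the absolute Frobenius of $Z^{(n_0)}$ factors through $Z_{\rm red}$. Therefore a power of the given bundle extends to $Z^{(n_0)}$, and then to a formal line bundle $\mathscr M$.

Now $\pi_*\mathscr M$ is a vector bundle on the completion of $\PP^d$ along $P$. The pair $(\PP^d,P)$ satisfies the effective Lefschetz condition (\cite{Ha}~IV, Theorem~1.5). This means that formal vector bundles along $P$, and homomorphisms between them, come uniquely from Zariski neighborhoods of $P$. We apply it to $\pi_*\mathscr M$ and to the action of $\pi_*\Oscr_X$. We obtain a coherent sheaf on a neighborhood of $Z$ whose completion is $\mathscr M$. It is invertible on a smaller neighborhood, and from there it extends to a line bundle on the smooth variety $U$.
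\end{proof}

The next lemma is the place where we use that $k$ is algebraic over $\FF_p$.

\begin{lemma}\label{Descent}
Let $Y$ be a projective $k$-scheme and let $g\colon Y_0\to Y$ be surjective with $Y_0$ smooth and projective. Let $\alpha\in H^2(Y)$ be such that $g^*\alpha$ is a combination of classes of divisors. Then there is a $\gamma\in\Pic(Y)\otimes\QQ_\ell$ with $g^*\alpha=g^*c_1(\gamma)$.
\end{lemma}

\begin{proof}
On a projective $k$-scheme every numerically trivial line bundle is torsion (\cite{Ke}~Lemma~2.16). In particular $N=\Pic(Y_0)\otimes\QQ$ is finite-dimensional, and we may view $g^*\alpha$ as an element of $N\otimes\QQ_\ell$. Let $p_1,p_2$ be the projections of $Y_1=Y_0\times_YY_0$. Every morphism $c$ from a smooth projective connected curve to $Y_1$ defines the linear form
\[
\mathscr M\mapsto\deg c^*(p_1^*\mathscr M\otimes p_2^*\mathscr M^{-1})
\]
on $N$. Let $N'$ be the common kernel of these forms. They are rational and vanish on $g^*\alpha$, hence $g^*\alpha\in N'\otimes\QQ_\ell$. It remains to show that every line bundle $\mathscr M$ with class in $N'$ has a power which comes from $Y$.

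After passing to a power there is an isomorphism $p_1^*\mathscr M\cong p_2^*\mathscr M$. Its failure to satisfy the cocycle condition is a unit on the projective scheme $Y_0\times_YY_0\times_YY_0$. Units of finite-dimensional $k$-algebras have finite order. So a further power of $\mathscr M$ carries a descent datum. By \cite{BS}~Theorem~4.1 it descends to the perfection of $Y$, whose Picard group is $\Pic(Y)[1/p]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Lefschetz}]
Let $\alpha\in H^2(U)$ be of weight $0$ with image zero in all $t(Z_i)$. Let $g\colon Y_0\to Z_{\rm red}$ be the disjoint union of smooth projective alterations of the components (\cite{dJ}). Then $g^*\alpha$ vanishes on a dense open subset, so it is a combination of classes of divisors. By Lemmas~\ref{Descent} and~\ref{PicLef} we may subtract from $\alpha$ a combination of classes of divisors on $U$ and assume that $g^*\alpha=0$.

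Extend $g$ to a proper hypercovering by smooth projective varieties. Its spectral sequence shows that the kernel of $g^*\colon H^2(Z)\to H^2(Y_0)$ has negative weights. Thus $\alpha|_Z=0$, and $\alpha=0$ by Lemma~\ref{WeakLef}.
\end{proof}


\section{Ekedahl-Oort strata of small dimension}

\subsection{Unitary Shimura varieties}
Let $E$ be a CM field and let $V$ be a skew-hermitian $E$-vector space of dimension $n$ and of arbitrary signature. Let $p$ be an odd prime which is unramified in $E$, and let $\Lambda\subset V_{\QQ_p}$ be a self-dual $O_E$-lattice. Let $G$ be the group scheme of unitary similitudes of $\Lambda$ and let $\mu$ be the cocharacter of the Shimura datum. We fix a neat level prime to $p$ and denote by $\Ascr_0$ the geometric special fiber of the corresponding moduli space of abelian varieties. It is smooth, say of dimension $d$. It is open and dense in its minimal compactification $\Ascr_0^*$, on which the Hodge line bundle $\omega$ is ample (\cite{Lan}~Theorem~7.2.4.1).

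Let $L$ be the field of fractions of $W(k)$, with Frobenius $\sigma$. Let $K=G(W(k))$ and let $\Ical\subset K$ be the standard Iwahori subgroup. The Ekedahl-Oort strata $\Ascr_0^w$ are indexed by a partially ordered subset $({}^JW,\preceq)$ of the Weyl group of $G$. We use the following facts.
\begin{enumerate}
\item[(E1)]
$\Ascr_0^w$ is equi-dimensional of dimension $\ell(w)$, and its closure is the union of the $\Ascr_0^{w'}$ with $w'\preceq w$ (\cite{VW}~Theorem~2).
\item[(E2)]
There is an element $\tau\in K\mu(p)K$ which represents an element of length zero of the extended affine Weyl group and has the following property. The Dieudonn\'e module with additional structure of a point of $\Ascr_0^w(k)$ is isomorphic to $(\Lambda\otimes W(k),g\sigma)$ for some $g\in\Ical\dot w\tau\Ical$. A point for which one can take $g=\tau$ lies in $\Ascr_0^1$ (\cite{VW}, \cite{Vi}~Theorem~1.1).
\item[(E3)]
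Let $Y^w$ be the reduced closure of $\Ascr_0^w$ in $\Ascr_0^*$. A positive power of $\omega|_{Y^w}$ has a section $h_w$ whose zero set is the union of the $Y^{w'}$ with $w'\prec w$ (\cite{Bo}~Chapter~6, see also \cite{GK}~\S6).
\end{enumerate}

\subsection{Strata of dimension at most three}
From now on we assume that $n\geq 7$ and that $p$ is inert for $E$.

\begin{proposition}\label{Short}
Let $w\in{}^JW$ with $\ell(w)\leq 3$. Then $\Ascr_0^w$ is contained in the supersingular locus, and $t(C)=0$ for the smooth locus $C$ of every irreducible component of $\Ascr_0^w$.
\end{proposition}

\begin{proof}
Put $\sigma'(y)=\tau\sigma(y)\tau^{-1}$ for $y\in G(L)$. This automorphism preserves $\Ical$ and acts on the affine Dynkin diagram of $G_L$. The diagram is a disjoint union of cycles with $n$ vertices, one for each embedding $E^+\to L$, and $\tau$ rotates each of them. As $p$ is inert for $E$, the smallest power of $\sigma'$ which preserves a given cycle reverses its orientation. It is therefore an involution of this cycle. Thus an orbit of $\sigma'$ meets each cycle in at most two vertices.

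Let $\Sigma$ be the union of the orbits of the simple reflections occurring in $w$. It meets each cycle in at most $6<n$ vertices. Hence it defines a $\sigma'$-stable parahoric subgroup $\Pcal\supset\Ical$. Its reductive quotient has Dynkin diagram $\Sigma$, so all of its simple factors are of type A. The set
\[
X(w)=\{\,y\in\Pcal/\Ical\ ;\ y^{-1}\sigma'(y)\in\Ical\dot w\Ical\,\}
\]
is the perfection of a Deligne-Lusztig variety of dimension $\ell(w)$ for this quotient.

Let $x\in\Ascr_0^w(k)$. By (E2) its Frobenius is $h\tau\sigma$ with $h\in\Ical\dot w\Ical\subset\Pcal$. By Lang's theorem $h=y^{-1}\sigma'(y)$ for some $y\in\Pcal$, that is, $h\tau=y^{-1}\tau\sigma(y)$. So the Dieudonn\'e module of $x$ is the lattice $y(\Lambda\otimes W(k))$ in the isocrystal $(V_L,\tau\sigma)$, with $y\in X(w)$. The Newton cocharacter of $\tau$ is central and defined over $\QQ_p$. As $p$ is inert for $E$, it is scalar. Thus $x$ is supersingular.

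The lattice $\Lambda\otimes W(k)$ defines a point $x_0$ which is $p$-isogenous to $x$, together with a trivialization of its Dieudonn\'e module. Conversely, every such trivialized point $x_0$ defines a morphism from the Rapoport-Zink space of $\tau$ to $\Ascr_0$ (\cite{RZ}~Chapter~6), and hence a morphism $X(w)\to\Ascr_0$ (\cite{Zhu}~Proposition~3.11). We have shown that the images of these morphisms cover $\Ascr_0^w$.

There are only finitely many images. Indeed, $x_0$ lies in the finite set $\Ascr_0^1$. Its trivializations form a torsor under the compact group $K\cap G(L)^{\sigma'}$, and the open subgroup $K\cap\Pcal^{\sigma'}$ preserves $X(w)$. Since $\Ascr_0^w$ is equi-dimensional of dimension $\dim X(w)$, each of its irreducible components is dominated by a component of $X(w)$ of the same dimension. Now the claim follows from Proposition~\ref{DL} and Lemma~\ref{Basic}~(1) and~(2).
\end{proof}

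\begin{theorem}\label{Unitary}
If $n\geq 7$ and $p$ is inert for $E$, then $t(\Ascr_0)=0$.
\end{theorem}

\begin{proof}
We may assume that $d>0$, so that $d\geq 6$. Let $Y_j$ be the reduced union of the $Y^w$ with $\ell(w)\leq j$. For $\ell(w)=j$ the section $h_w$ vanishes on the intersection of $Y^w$ with the union of all other $Y^{w'}\subset Y_j$. Hence a power of $h_w$ extends by zero to $Y_j$. A sum of such powers is a section on $Y_j$ with zero set $Y_{j-1}$. As $\omega$ is ample, a power of this sum lifts to $\Ascr_0^*=Y_d$. By descending induction, $Y_3$ is the common zero set of $d-3$ sections of powers of $\omega$.

By Proposition~\ref{Short} the closed set $Y_3\cap\Ascr_0$ parameterizes supersingular abelian varieties. These have potentially good reduction, so $Y_3\cap\Ascr_0$ is proper. As it is dense in $Y_3$, we get $Y_3\subset\Ascr_0$.

Let $U$ be a connected component of $\Ascr_0$ and let $X$ be its closure in $\Ascr_0^*$. Then $Z=X\cap Y_3$ is non-empty and its components have dimension at least $3$. So they are closures of components of three-dimensional strata. Theorem~\ref{Lefschetz} and Proposition~\ref{Short} give $t(U)=0$.
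\end{proof}


\section{Theta forms}

\subsection{Binary theta series as $2$-forms}
We treat two cases at once. In the \emph{Hilbert case} $F$ is real quadratic, $m=1$ and $D_0=\hfr^2$. In the \emph{Siegel case} $F=\QQ$, $m=2$ and $D_0=\hfr_2$. The group $G_0=\Sp_{2m}(F)$ acts on $D_0$. We write the points of $D_0$ as symmetric $2\times 2$ matrices $z$, which are diagonal in the Hilbert case.

Let $E$ be an imaginary quadratic field or, in the Hilbert case, a CM quadratic extension of $F$ which is not biquadratic. Put $M=(EF)^m$. A CM type $\Phi$ of $E$ induces a CM type of $EF$, and with it we identify $M_\RR=\CC^2$. We view a totally positive $\xi\in F$ as a real diagonal $2\times 2$ matrix and put $q_z(x)=\bar x^{t}\xi zx$ for $x\in M_\RR$. A \emph{test function} on a $\QQ$-vector space is a function which is supported on a lattice and invariant under a sublattice of finite index. For a test function $\varphi$ on $M$ we define the $2$-form
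\begin{equation}\label{DefTheta}
\eta_\varphi=\sum_{x\in M}\varphi(x)\,e(q_z(x))\,(dz\,x)_1\wedge(dz\,x)_2
\end{equation}
on $D_0$. In the Hilbert case the last factor is $x_1x_2\,dz_1\wedge dz_2$.

Let $\Theta_E$ be the span of the $\eta_\varphi$ for all $\Phi$, $\xi$ and $\varphi$. By the transformation law of theta series with harmonic coefficients, $\Theta_E$ is stable under $G_0$ and each of its elements is fixed by a congruence subgroup.

\begin{theorem}\label{ThetaAlgebraic}
Let $\Gamma_0\subset G_0$ be a neat congruence subgroup and let $S=\Gamma_0\backslash D_0$, viewed as a variety over $\Qbar$. Then every $\Gamma_0$-invariant element of $\Theta_E$ lies in $t_E(S)_\CC$.
\end{theorem}

\subsection{Extension to a unitary group}

\begin{proposition}\label{Extension}
Given $\eta_\varphi$, there exist a skew-hermitian $E$-vector space $V$ of dimension at least $7$, an embedding $G_0\subset\SU(V)$, and a compatible holomorphic embedding of $D_0$ into the symmetric domain $D$ of $\SU(V)$, such that $\eta_\varphi$ is the restriction of a holomorphic $2$-form on $D$ which is invariant under a congruence subgroup of $\SU(V)$. The signature of $V$ is $(7,2)$ if $E$ is quadratic, and $(6,1)$ at both real places if $E$ is quartic.
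\end{proposition}

\begin{proof}
\emph{Step 1: Theta constants.} For a $\QQ$-vector space $N$ let $\hfr(N)$ be the space of complex valued quadratic forms $q$ on $N_\RR$ such that $Y=\operatorname{Im}q$ is positive definite. This is the Siegel space of the symplectic space $V=N\oplus N^\vee$. The projection to $N_\CC$ trivializes the Hodge bundle $\Escr\subset V_\CC\otimes\Oscr$, and $Y$ is its Hodge metric. We identify $\Sym^2\Escr$ with $\Omega^1$ by $xy\mapsto dq(x,y)$. Let $\delta$ be a constant generator of $\det\Escr$. For a test function $\psi$ on $N$ we put
\[
\vartheta=\sum_{x\in N}\psi(x)e(q(x)),\qquad
h=\sum_{x\in N}\psi(x)e(q(x))\,x^2-\frac{1}{8\pi}\,\vartheta\,Y^{-1}.
\]
Then $\vartheta$ is a modular form of weight $1/2$, and the real analytic section $h$ of $\Sym^2\Escr$ is its Maass-Shimura derivative. Therefore $h\otimes\delta^{1/2}$ is invariant up to sign under a congruence subgroup of $\Sp(V)$.

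\smallskip

\emph{Step 2: The unitary group.} Let $E$ act on $M\oplus M^\vee$ by multiplication on $M$ and by the conjugate transpose on $M^\vee$. The Hodge structures defined by the $q_z$ are stable under $E$. The group $G_0$ acts $E$-linearly on $M\oplus M^\vee\cong F^{2m}\otimes_FEF$, and $z\mapsto q_z$ is equivariant.

Let $A_1$ be the fifth power of a polarized abelian variety with complex multiplication by $E$, such that $E$ acts on its Hodge space through $\Phi$. Write its rational homology as $N_1\oplus N_1^\vee$ and let $q_1\in\hfr(N_1)$ be its period point. We put $N=M\oplus N_1$. Then $V$ is a skew-hermitian $E$-vector space of the stated signature. Its domain $D$ is the locus of $E$-stable Hodge structures in $\hfr(N)$, and we embed $D_0$ by $z\mapsto q_z\oplus q_1$.

Over $D$ there is a holomorphic orthogonal decomposition $\Escr=\Escr_+\oplus\Escr_-$ such that $E$ acts on $\Escr_+$ through $\Phi$ and on $\Escr_-$ through $\bar\Phi$. The bundle $\Escr_-$ has rank $2$. The tangent vectors of $D$ lie in the summand $\Escr_+^\vee\otimes\Escr_-^\vee$ of $\Sym^2\Escr^\vee$. The $\Phi$-part of the constant bundle $V_\CC\otimes\Oscr$ is an extension of $\Escr_-^\vee$ by $\Escr_+$, and $\SU(V)$ acts trivially on its determinant. Hence there is an equivariant isomorphism
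\begin{equation}\label{SquareRoot}
(\det\Escr_-)^{\otimes 2}\cong\det\Escr.
\end{equation}
As $D$ is contractible, $\det\Escr_-$ has a holomorphic section $s$ with $s^2=\delta$.

\smallskip

\emph{Step 3: The form.} Let $h_+$ be the component of $h|_D$ in $\Sym^2\Escr_+$. We claim that it is holomorphic. Up to a constant, $\bar\partial h$ equals $\vartheta\,Y^{-1}d\bar q\,Y^{-1}$. Here $Y^{-1}d\bar q\,Y^{-1}$ is the image of $dq$ under the antilinear map $\Sym^2\Escr^\vee\to\Sym^2\Escr$ given by the Hodge metric. Along $D$ it therefore lies in $\Escr_+\otimes\Escr_-$. This proves the claim.

Define $\kappa\colon\Sym^2\Escr_+\otimes\det\Escr_-\to\Omega^2_D$ by $x^2\otimes(y\wedge y')\mapsto(xy)\wedge(xy')$, and put
\[
\eta=\kappa(h_+\otimes s).
\]
This is a holomorphic $2$-form on $D$. By Step~1 it is invariant up to sign under a congruence subgroup of $\SU(V)$, so it is invariant under a subgroup of finite index. The group $\SU(V)$ is simply connected and isotropic over the totally real field $E^+$, and its real rank is $2$. Hence its congruence kernel is central (\cite{Rag}) and trivial (\cite{PR}). Thus $\eta$ is invariant under a congruence subgroup.

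\smallskip

\emph{Step 4: The restriction.} We take $\psi=\varphi\otimes\psi_1$, where $\psi_1$ is the characteristic function of a lattice in $N_1$. If the lattice is sparse enough, its theta constant $\vartheta_1$ at $q_1$ is close to $1$ and in particular not zero.

Over $D_0$ we have $\Escr_+=M_+\oplus N_{1,\CC}$ and $\Escr_-=M_-$, where $M_\CC=M_+\oplus M_-$ is the constant decomposition in which $x\in M$ has the components $x\in\CC^2$ and $\bar x\in\CC^2$. Let $e_1,e_2$ be the standard basis of $M_-$. Both $M_+$ and $M_-$ are the Hodge bundle of $D_0$ with its standard frame. Hence $(e_1\wedge e_2)^2\mapsto\delta$ is equivariant for the real points of $G_0$. As they act transitively on $D_0$, this map is a constant multiple of \eqref{SquareRoot}. So $s|_{D_0}$ is a constant multiple of $e_1\wedge e_2$.

Along $D_0$ the form $dq$ vanishes if one argument lies in $N_{1,\CC}$. Therefore only the component of $h_+$ in $\Sym^2M_+$ contributes to $\eta|_{D_0}$. As $(\operatorname{Im}q_z)^{-1}$ lies in $M_+\otimes M_-$, this component is $\vartheta_1\sum_x\varphi(x)e(q_z(x))x^2$. Finally $dq_z(x,e_i)=\frac12(\xi\,dz\,x)_i$ for $x\in M_+$. Thus $\eta|_{D_0}$ is a non-zero constant times $\eta_\varphi$.
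\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThetaAlgebraic}]
By Section~\ref{SecSpec} we may shrink $\Gamma_0$. So it is enough to treat one form $\eta_\varphi$. Let $\eta$ be an extension as in Proposition~\ref{Extension}. For a sufficiently small level, $\eta$ is a form on a geometric component $U=\Gamma\backslash D$ of the moduli space attached to $V$. After shrinking $\Gamma_0$ we have a morphism of connected Shimura varieties $f\colon S\to U$ over $\Qbar$ with $f^*\eta=\eta_\varphi$.

The boundary of the minimal compactification of $U$ has codimension $8$ or $12$. By Flenner's theorem (\cite{Fl}), a $2$-form on the smooth locus of a normal variety extends to a resolution if the singular locus has codimension at least $4$. Hence $\eta\in t^{2,0}(U)$. Theorem~\ref{Unitary} applies at all places over all but finitely many of the primes that are inert for $E$. Therefore $t_E(U)=t(U)$, and $\eta_\varphi$ lies in $f^*t(U)_\CC\subset t_E(S)_\CC$.
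\end{proof}


\section{Hilbert modular surfaces}\label{SecHilbert}

\subsection{The cohomology}
Let $F$ be real quadratic and let $N\geq 3$. Let $S$ be the Shimura surface for $\GL_2$ over $F$ whose level $K$ is the principal congruence subgroup of level $N$. It is the coarse moduli space of abelian surfaces with an action of $O_F$ and a level-$N$ structure. For almost all $p$ it has a smooth reduction $S_p$ with a smooth toroidal compactification (\cite{Rap}). By Lemma~\ref{Basic}, Theorem~\ref{IntroHilbert} follows if we show, for each $N$ and a set of primes of density one, that no eigenvalue of Frobenius on $t(S_p)$ is a root of unity.

We extend coefficients to $\Qbar_\ell\cong\CC$. Let $\Pi$ be the finite set of cuspidal automorphic representations generated by holomorphic forms of weight $(2,2)$ and level $K$. For $\pi\in\Pi$ let $\rho_\pi$ be the two-dimensional representation of $\Gal(\Qbar/F)$ attached to $\pi$, and let $\rho'_\pi$ be its conjugate under the non-trivial automorphism of $F$. We use the following results.
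\begin{enumerate}
\item[(H1)]
As a module for the Hecke algebra and the Galois group, $t(S)\otimes\Qbar_\ell$ is a quotient of the cuspidal cohomology $\bigoplus_{\pi\in\Pi}\pi_f^K\otimes V_\pi$. On an open subgroup of the Galois group one has $V_\pi\cong\Hom(\rho_\pi,\rho'_\pi)$ (\cite{BL} and \cite{HLR}, and \cite{Ne} for the semisimplicity).
\item[(H2)]
Classes fixed by an open subgroup of the Galois group are algebraic, so they map to zero in $t(S)\otimes\Qbar_\ell$ (\cite{HLR}, \cite{Kl}, \cite{MR}).
\end{enumerate}
For a prime $\pfr$ of $F$ not dividing $N$, let $a_\pfr$ and $s_\pfr$ be the eigenvalues on $\pi_f^K$ of the usual Hecke operators $T_\pfr$ and $S_\pfr$. The number $s_\pfr$ is a root of unity. Let $\alpha_\pfr,\beta_\pfr$ be the roots of $X^2-a_\pfr X+s_\pfr N\pfr$, and put $r_\pfr=\alpha_\pfr/\beta_\pfr$. Up to inversion this is the ratio of the eigenvalues of Frobenius at $\pfr$ in $\rho_\pi$. We write $r\sim r'$ if $rr'$ or $r/r'$ is a root of unity.

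\begin{lemma}\label{Congruence}
For almost all $p$ and every $\pfr\mid p$ there is a finite endomorphism $\phi_\pfr$ of $S_p$ of degree $N\pfr$. These endomorphisms commute with each other and with the Hecke operators prime to $p$, and their product is the Frobenius. On $t(S_p)$ one has
\[
(\phi_\pfr^*)^2-T_\pfr\phi_\pfr^*+N\pfr\,S_\pfr=0.
\]
\end{lemma}

\begin{proof}
This is the congruence relation of Eichler and Shimura (compare the appendix of \cite{Ne}). The map $\phi_\pfr$ divides an abelian surface $A$ by the $\pfr$-part of the kernel of its Frobenius. Only the relation needs proof. The correspondence $T_\pfr$ consists of the pairs $(A,A/C)$, where $C\subset A[\pfr]$ is an $O_F$-stable subgroup of order $N\pfr$, and $S_\pfr$ sends $A$ to $A/A[\pfr]$.

If $A$ is ordinary, then $C$ is multiplicative or \'etale. In the first case $A/C=\phi_\pfr(A)$, and in the second $\phi_\pfr(A/C)=S_\pfr(A)$. The two parts have degrees $1$ and $N\pfr$ over the first factor. As $T_\pfr$ has degree $N\pfr+1$, both occur with multiplicity one in its specialization. All other components of the specialization to the compactification lie over a curve in the first factor, so they act by zero on $t(S_p)$. Hence $T_\pfr=\phi_\pfr^*+S_\pfr\phi_{\pfr*}$ on $t(S_p)$. Now compose with $\phi_\pfr^*$.
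\end{proof}

\subsection{Forms with complex multiplication}
Suppose that $\pi\in\Pi$ has complex multiplication. Then it is induced from a Hecke character $\chi$ of a CM quadratic extension $\tilde E$ of $F$, and the infinity type of $\chi$ is a CM type $\{\sigma_1,\sigma_2\}$. If $\tilde E$ is biquadratic, this CM type is induced from an imaginary quadratic subfield, which we call $E_\pi$. Otherwise we put $E_\pi=\tilde E$. In both cases $\tilde E=E_\pi F$.

\begin{proposition}\label{HilbertCM}
Let $\pi$ have complex multiplication. For all but finitely many $p$ the following holds. If $r_\pfr$ is a root of unity for all $\pfr\mid p$, then the $\pi$-part of $t(S_p)$ is zero.
\end{proposition}

\begin{proof}
Let $E=E_\pi$. We first show that the hypothesis forces $p$ to be inert for $E$, if $p$ is unramified.

Let $E$ be quadratic. Up to a character of finite order, $\chi$ is the composition of the norm with a character of $E$ of infinity type $(1,0)$. If $p$ splits in $E$, the values of the latter at the two primes over $p$ have different valuations. So $r_\pfr$ is not a root of unity.

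Let $E$ be quartic and suppose that $\pfr=\mathfrak P\bar{\mathfrak P}$ in $E$. Let $\varpi$ generate a suitable power of $\mathfrak P$ and put $u=\varpi/\bar\varpi$. Then $\sigma_1(u)\sigma_2(u)$ is a power of $r_\pfr$, and hence a root of unity. As $E$ is not biquadratic, its four CM types are Galois conjugate. So $\sigma_1(u)\sigma_2(u)^{-1}$ is a root of unity as well, and therefore so is $u$. This is absurd because $u$ is not a unit.

The sum of the parts of $t(S)$ which belong to the representations $\pi'$ with $E_{\pi'}=E$ is a rational Hodge substructure. By Hecke's construction of these representations by theta series (\cite{JL}~\S12), its $(2,0)$-part consists, on each component of $S$, of elements of $\Theta_E$. By Theorem~\ref{ThetaAlgebraic} and \eqref{Generated} it is contained in $t_E(S)$.
\end{proof}

\subsection{Proof of Theorem~\ref{IntroHilbert}}

\begin{definition}\label{DefRegular}
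Let $p$ be prime to $N$ and unramified in $F$. We call $p$ \emph{regular} if the following conditions hold for every $\pi\in\Pi$.
\begin{enumerate}
\item[(a)]
If $\pi$ has no complex multiplication, then none of the $r_\pfr$ with $\pfr\mid p$ is a root of unity.
\item[(b)]
If $p=\pfr\pfr'$ splits in $F$, if $r_\pfr\sim r_{\pfr'}$, and if $r_\pfr$ is not a root of unity, then $\rho_\pi\cong\rho'_\pi$ on an open subgroup.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Density}
The regular primes have density one.
\end{lemma}

\begin{proof}
We fix $\pi$. The numbers $r_\pfr$ have bounded degree, so only finitely many roots of unity can occur in (a) and (b). The projectivizations of $\rho_\pi$ and $\rho'_\pi$ define a homomorphism
\[
\Gal(\Qbar/\QQ)\longrightarrow(\PGL_2\times\PGL_2)\rtimes\langle s\rangle,
\]
where $s$ exchanges the factors. Let $H$ be the Zariski closure of its image. By Chebotarev's theorem, the primes with Frobenius in a closed, nowhere dense and conjugation invariant subset of $H$ have density zero.

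Assume that $\pi$ has no complex multiplication. Then $H_0=H\cap(\PGL_2\times\PGL_2)$ surjects onto both factors. By Goursat's lemma it is the whole product or, after conjugation, the diagonal. In the second case $H=H_0\times\langle s\rangle$. If Frobenius at $p$ is $(a,b)\in H_0$, then $r_\pfr$ and $r_{\pfr'}$ are the ratios of the eigenvalues of $a$ and of $b$. If it is $(a,b)s$, then $r_\pfr$ is the ratio of the eigenvalues of $ab$. None of these ratios is constant on a component of $H$. This proves that (a) holds with density one. If $H_0$ is the product, then $r_\pfr\sim r_{\pfr'}$ has density zero. If it is the diagonal, then $\rho'_\pi$ is a twist of $\rho_\pi$. Comparing determinants we see that the twist has finite order, so (b) always holds.

Now assume that $\pi$ has complex multiplication. A prime as in (b) splits completely in the Galois closure of $\tilde E$. On the Galois group of that field, $\rho_\pi$ and $\rho'_\pi$ are sums of two characters, with ratios $\psi$ and $\psi'$ say. If $\psi\psi'$ and $\psi/\psi'$ both have infinite order, then $r_\pfr\sim r_{\pfr'}$ has density zero. Otherwise $\rho_\pi\cong\rho'_\pi$ on an open subgroup.
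\end{proof}

\begin{theorem}\label{HilbertMain}
For all but finitely many regular primes $p$, no eigenvalue of Frobenius on $t(S_p)$ is a root of unity.
\end{theorem}

\begin{proof}
The spaces $\pi_f^K$ are pairwise non-isomorphic simple modules for the Hecke algebra prime to $p$. So the $\pi$-part of $t(S_p)$ is $\pi_f^K\otimes\bar V_\pi$ for a quotient $\bar V_\pi$ of $V_\pi$, and the $\phi_\pfr^*$ act on $\bar V_\pi$. Let $R_\pi\subset\bar V_\pi$ be the sum of the generalized eigenspaces of Frobenius for roots of unity. We have to show that $R_\pi=0$.

\smallskip

\emph{Case 1: All $r_\pfr$ with $\pfr\mid p$ are roots of unity.} Then $\pi$ has complex multiplication by (a), and $\bar V_\pi=0$ by Proposition~\ref{HilbertCM}.

\smallskip

\emph{Case 2: $p=\pfr$ is inert in $F$ and $r_\pfr$ is not a root of unity.} By Lemma~\ref{Congruence} the eigenvalues of Frobenius on $\bar V_\pi$ are among $\alpha_\pfr/p$ and $\beta_\pfr/p$. Their squares are $s_\pfr r_\pfr^{\pm1}$. Hence $R_\pi=0$.

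\smallskip

\emph{Case 3: $p=\pfr\pfr'$ splits in $F$ and $r_\pfr$ is not a root of unity.} By (H1) the squares of the eigenvalues of Frobenius on $V_\pi$ are $(r_\pfr r_{\pfr'})^{\pm1}$ and $(r_\pfr/r_{\pfr'})^{\pm1}$, up to roots of unity. So we may assume that $r_\pfr\sim r_{\pfr'}$. Then exactly two of the four eigenvalues are roots of unity, and $\rho_\pi\cong\rho'_\pi$ on an open subgroup by (b). If $\pi$ has complex multiplication, an open subgroup has a two-dimensional space of invariants in $V_\pi$, and $R_\pi=0$ by (H2). Otherwise there is an invariant line, and $\dim R_\pi\leq 1$.

Suppose that $\dim R_\pi=1$. Then $\phi_\pfr^*$ acts on $\pi_f^K\otimes R_\pi$ by a scalar $c$, and $c\in\{\alpha_\pfr,\beta_\pfr\}$ by Lemma~\ref{Congruence}. The pairing on $t(S_p)$ puts this space in duality with $\tilde\pi_f^K\otimes R_{\tilde\pi}$, where $\tilde\pi$ is the contragredient of $\pi$. Now $\tilde\pi$ is the twist of $\pi$ by the inverse of its central character. This character is trivial on $\det K$, so it defines a function on the set of connected components of $S$. That set is a torsor under a ray class group, on which $\phi_\pfr$ and Frobenius act by translations. Therefore multiplication by this function, or by its inverse, identifies the $\pi$-part with the $\tilde\pi$-part and commutes with $\phi_\pfr^*$ and with Frobenius up to roots of unity.

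It follows that $\phi_\pfr^*$ acts on $\tilde\pi_f^K\otimes R_{\tilde\pi}$ by $\zeta c$ for a root of unity $\zeta$. As $\phi_\pfr^*$ multiplies the pairing by $p$, we get $\zeta c^2=p$. But $c^2=p\,s_\pfr r_\pfr^{\pm1}$. So $r_\pfr$ is a root of unity, a contradiction.
\end{proof}

Together with Lemma~\ref{Density} this proves Theorem~\ref{IntroHilbert}.


\section{Elliptic modular surfaces and Siegel threefolds}\label{SecOther}

In this section $\Theta_E$ refers to the Siegel case, so $E$ is imaginary quadratic.

\subsection{Elliptic modular surfaces}
Let $B$ be the elliptic modular surface over $X_1(N)$. Its Mordell-Weil group over $\CC$ is finite. The map $f\mapsto f(\tau)\,d\tau\wedge du$, where $u$ is the coordinate on the fibers, identifies $S_3(\Gamma_1(N))$ with $t^{2,0}(B)$, and $t(B)$ has twice this dimension (\cite{Shi1}). The space $t(B)\otimes\Qbar_\ell$ is the sum of parts indexed by the newforms $f$ of level dividing $N$. On the $f$-part the eigenvalues of Frobenius at $p$ are $\alpha_p/p$ and $\beta_p/p$, where $\alpha_p,\beta_p$ are the roots of the Hecke polynomial of $f$ (\cite{De1}).

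\begin{lemma}\label{WeightThree}
If $f$ has complex multiplication by $E$, then the $f$-part is contained in $t_E(B)\otimes\Qbar_\ell$.
\end{lemma}

\begin{proof}
The sum of these parts for all such $f$ is a rational Hodge substructure. Its $(2,0)$-part consists of combinations of forms
\begin{equation}\label{BoundaryForm}
\sum_{x\in E}\varphi_1(x)\,x^2e(\xi x\bar x\tau)\,d\tau\wedge du.
\end{equation}
By \eqref{Generated} and Section~\ref{SecSpec} it suffices to show that each of these lies in $t_E(B')_\CC$, where $B'$ is the universal elliptic curve over $Y(N')$ for a sufficiently divisible $N'$.

Let $\varphi=\varphi_1\otimes\mathbf 1_{O_E}$, and choose $N'$ such that $\eta_\varphi$ is a form on the Siegel threefold of principal level $N'$. Let $S^+$ be Igusa's smooth compactification of this threefold (\cite{Ig}). Write $z=\left(\begin{smallmatrix}\tau&u\\u&\tau'\end{smallmatrix}\right)$ and $q'=e(\tau'/N')$. Then $\tau,u,q'$ are local coordinates along an open part of a boundary divisor of $S^+$, and this part is isomorphic to $B'$ after rescaling $u$.

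The terms of \eqref{DefTheta} with $x_2\neq 0$ are multiples of $q'$ or of $dq'$, so they restrict to zero on the divisor $q'=0$. The terms with $x_2=0$ give \eqref{BoundaryForm}. By Theorem~\ref{ThetaAlgebraic} we have $\eta_\varphi\in t_E(S^+)_\CC$, so its restriction lies in $t_E(B')_\CC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{IntroElliptic}]
The numbers $\alpha_p/p$ and $\beta_p/p$ are roots of unity if and only if $\alpha_p/\beta_p$ is one. If $f$ has no complex multiplication, this has density zero, as in Lemma~\ref{Density}. If $f$ has complex multiplication by $E$ and $p$ splits in $E$, it does not happen, because $\alpha_p$ and $\beta_p$ have different valuations. If $p$ is inert in $E$ and large, the $f$-part specializes to zero by Lemma~\ref{WeightThree}.

Thus for a set of primes of density one, the kernel of the specialization map is exactly the sum of the parts of the last kind, and no eigenvalue on the quotient is a root of unity. This gives the Tate conjecture, which implies the conjecture of Birch and Swinnerton-Dyer for the generic fiber (\cite{Mi}). For almost all $p$ the singular fibers of $B$ and of its reduction have the same types. By the Shioda-Tate formula the geometric Mordell-Weil rank is then the dimension of the kernel.
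\end{proof}

\subsection{Siegel threefolds}
Weissauer (\cite{We}) has shown that every holomorphic $2$-form on $\hfr_2$ which is invariant under a congruence subgroup is a sum of theta series of positive definite binary quadratic forms. In our notation it lies in $\sum_E\Theta_E$.

\begin{proof}[Proof of Theorem~\ref{IntroSiegel}]
By Weissauer's theorem and \eqref{Generated} there is a neat congruence subgroup $\Gamma_0\subset\Gamma$ with the following property. The image of $t(X)$ in $t(S)$, where $S=\Gamma_0\backslash\hfr_2$, lies in a finite sum $\sum_ET_E$, where $T_E$ is the Hodge substructure generated by the $\Gamma_0$-invariant elements of $\Theta_E$. By Theorem~\ref{ThetaAlgebraic}, $T_E$ specializes to zero at almost all primes that are inert in $E$. By Lemma~\ref{Basic} it now suffices to show the following. For almost all primes that split in $E$, the space $T_E\otimes\QQ_\ell$ lies in a subspace which is stable under a power of Frobenius and on which no eigenvalue is a root of unity.

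For $g\in\Sp_4(\QQ)$ the translate by $g$ of the diagonal embedding $\hfr^2\subset\hfr_2$ induces a morphism $i_g\colon Y(N')^2\to S$ for suitable $N'$. A non-zero holomorphic $2$-form on $S$ has a non-zero pullback under some $i_g$. Indeed, $\Sp_4(\QQ)$ is dense in $\Sp_4(\RR)$, and the stabilizer of a point acts irreducibly on the second exterior power of the tangent space. By \eqref{Generated} finitely many of the $i_g^*$ are therefore jointly injective on $t(S)$.

The space $\Theta_E$ is stable under $\Sp_4(\QQ)$. So by \eqref{DefTheta} the pullback under $i_g$ of an element of $\Theta_E$ is a sum of products $f_1(z_1)dz_1\wedge f_2(z_2)dz_2$, where $f_1$ and $f_2$ are cusp forms of weight $2$ with complex multiplication by $E$. Let $C$ be an elliptic curve over $\Qbar$ with complex multiplication by $E$. By a theorem of Shimura (\cite{Sh1}), the forms $f_i\,dz$ are combinations of pullbacks of differentials under morphisms from a modular curve to $C$. Hence, for $N'$ divisible enough, $i_g^*T_E$ lies in the sum $T_{E,g}$ of the images of $t(C\times C)$ under finitely many morphisms $Y(N')^2\to C\times C$.

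The intersection of the spaces $(i_g^*)^{-1}T_{E,g}$, tensored with $\QQ_\ell$, contains $T_E$ and is stable under an open subgroup of the Galois group. As a module for this subgroup it is a subquotient of a sum of copies of $t(C\times C)\otimes\QQ_\ell$. At a prime of good reduction that splits in $E$ the curve $C$ is ordinary. If $\varpi$ is its Frobenius, the eigenvalues on $t(C\times C)\otimes\QQ_\ell$ are $(\varpi/\bar\varpi)^{\pm1}$, and these are not roots of unity.
\end{proof}


\appendix
\section{Appendix on Deligne-Lusztig varieties of small dimension}

Let $H$ be a connected reductive group over $\FF_q$ with Frobenius $\sigma$ and Weyl group $W$. For $w\in W$ let $X(w)$ be the variety of Borel subgroups $B$ such that $B$ and $\sigma(B)$ are in relative position $w$. It is smooth of pure dimension $\ell(w)$. We recall some standard facts.
\begin{enumerate}
\item[(D1)]
If $w=ab$ and $\ell(w)=\ell(a)+\ell(b)=\ell(b\sigma(a))$, then $X(w)$ and $X(b\sigma(a))$ are universally homeomorphic. If $s$ is a simple reflection with $\ell(sw\sigma(s))=\ell(w)-2$, then a dense open subset of $X(w)$ is universally homeomorphic to a $\mathbb G_m$-bundle over $X(sw)$ (\cite{DL}, proof of Theorem~1.6).
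\item[(D2)]
Every $w$ can be transformed into an element of minimal length in its $\sigma$-conjugacy class by steps $w\mapsto sw\sigma(s)$ which do not increase the length. If $w$ has minimal length and lies in no proper $\sigma$-stable standard parabolic subgroup, then $w\sigma$ fixes no non-zero vector in the span of the roots (\cite{GKP}, \cite{He}~\S7).
\item[(D3)]
$X(w)$ has a smooth projective compactification (\cite{DL}~9.11). The eigenvalues of Frobenius on the cohomology of $X(w)$ are roots of unity times powers of $q^{1/2}$ (\cite{Lu2}~3.9). In particular the Picard variety of the compactification is supersingular.
\item[(D4)]
Let $H$ be $\FF_q$-simple of type A, let $r\geq 2$ be the number of orbits of $\sigma$ on the simple reflections, and let $w$ be a product of one reflection from each orbit. Then all weights of $H_c^{2r-2}(X(w),\QQ_\ell)$ are at most $2r-3$. This follows from Lusztig's table of eigenvalues (\cite{Lu1}~(7.3), and (1.18) for the reduction to absolutely simple groups).
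\end{enumerate}

\begin{proposition}\label{DL}
Assume that all simple factors of $H_k$ are of type A. If $\ell(w)\leq 3$, then $t(X(w))=0$.
\end{proposition}

\begin{proof}
We use induction on $\ell(w)$. The case $\ell(w)\leq 1$ is clear. By (D1), (D2) and Lemma~\ref{Basic} we may assume that $w$ has minimal length in its $\sigma$-conjugacy class. The variety $X(w)$ is a disjoint union of copies of the corresponding variety for the smallest $\sigma$-stable standard Levi subgroup whose Weyl group contains $w$. That variety is a product over the $\FF_q$-simple factors of the adjoint group. By (D3) and Lemma~\ref{Basic}~(4) we may therefore assume that $H$ is $\FF_q$-simple and that $w$ lies in no proper $\sigma$-stable standard parabolic subgroup.

Let $r$ be the number of orbits of $\sigma$ on the $n$ simple reflections, so that $r\leq\ell(w)$. On the span of the roots $\sigma$ has determinant $(-1)^{n-r}$. By (D2) the orthogonal map $w\sigma$ has no fixed vector, so its determinant is $(-1)^n$. Hence $\ell(w)\equiv r\pmod 2$. This leaves two cases.

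If $\ell(w)=r$, then (D4) and Poincar\'e duality show that $H^2(X(w))$ has no part of weight zero.

Otherwise $r=1$ and $\ell(w)=3$. Then $W$ is a product of copies of $S_2$ or of $S_3$ which $\sigma$ permutes cyclically. By steps $ab\mapsto b\sigma(a)$ we move all components of $w$ into one factor. These steps do not increase the length, so by minimality they preserve it. Thus the factors are $S_3$, and by (D1) we may assume that $w$ is the longest element of one of them. Then $X(w)$ is isomorphic to an open subset of the flag variety of $\SL_3$, which is rational.
\end{proof}


\end{document}
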